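\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\QED}{\hspace*{\fill}{\em Q.E.D.}\par\medskip}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\bE{{\mathbb E}}
\def\bP{{\mathbb P}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cP{{\mathcal P}}
\def\ri{{\mathrm i}}
\def\la{\lambda}
\def\vp{\varphi}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}

\begin{document}

\begin{center}
{\Large\bf Generalized hydrodynamics of the hyperbolic Sutherland gas
in an external field from Ruijsenaars duality}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Generalized hydrodynamics is expected to govern an integrable gas on the Euler scale even when a slowly varying external potential destroys its conservation laws. We derive this from Newton's equations for the hyperbolic Sutherland gas, also called the Calogero fluid. For arbitrary initial data obeying moment bounds, every limit point of the local spectral density solves the hydrodynamic equations with the predicted force term. For a class of smooth local equilibrium data, the density converges almost surely, for all times, to a global smooth solution. Without the external potential, convergence requires neither randomness nor smoothness. No smallness of the density or of the potential is assumed. The proofs compare the two models of the reduced phase space that underlie Ruijsenaars duality.
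\end{abstract}

\section{Introduction}

This paper concerns the passage from Newton's equations to hydrodynamics. For an ordinary fluid at positive density, the Euler equations have been derived only after adding noise to the dynamics \cite{OVY}. For an integrable gas the expected limit is generalized hydrodynamics \cite{El,CDY,BCDF}, reviewed in \cite{Sp}. Doyon and Yoshimura \cite{DY} predicted that this theory survives the addition of a slowly varying external potential, although such a potential breaks integrability and can make the motion chaotic \cite{CBM}. This is the form in which the theory is compared with experiments on trapped gases \cite{SBDD}.

For a long time the hydrodynamic limit was known only for hard rods \cite{BDS}, joined later by the box-ball system \cite{CS}. Aggarwal \cite{Ag} justified the quasi-particle picture for the Toda lattice in thermal equilibrium, and Aggarwal and Nicoletti \cite{AN} have very recently proved a hydrodynamic limit for that lattice. Related progress on the KdV soliton gas is due to Doyon \cite{Do}. These works deal with the unperturbed integrable dynamics. Kinetic equations for Calogero models with vanishing scattering shift are studied in \cite{BKMC,BE}. We know of no rigorous derivation of the prediction of \cite{DY} for a gas whose scattering shift depends on the momenta. For the hyperbolic Sutherland gas, whose hydrodynamic equations were proposed by Spohn \cite{Sp}, we know of none even without the potential.

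The gas in question consists of $N$ particles on the line with the Hamiltonian
\be
H=\frac12\sum_{i=1}^Np_i^2+\sum_{i<j}U(q_i-q_j)+\sum_{i=1}^NV(q_i/N),
\qquad U(r)=\frac{g^2}{4\sinh^2(r/2)},\quad g>0.
\label{H}\ee
We assume throughout that $V$ is smooth and that each of its derivatives of order at least two is bounded. Harmonic traps are thus included. We put $F:=-V'$. The Lax matrix
\be
L_{jk}=p_j\delta_{jk}+(1-\delta_{jk})\frac{\ri g}{2\sinh((q_j-q_k)/2)}
\label{L}\ee
attaches to the $i$-th particle the probability measure $\mu_i$ on $\bR$ given by $\mu_i(f)=f(L)_{ii}$. With $\tau$ denoting the time of (\ref{H}), the Euler variables are $t=\tau/N$ and $x_i=q_i/N$. Our object of study is
\be
\rho^N_t(dx,d\la):=\frac1N\sum_{i=1}^N\delta_{x_i}(dx)\,\mu_i(d\la).
\label{emp}\ee
Its integrals against $1$, $\la$ and $\la^2/2$ are the densities of particles, of momentum and of kinetic plus interaction energy. The predicted equations for its limit are
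\be
\partial_t\rho+\partial_x(v\rho)+F(x)\,\partial_\la\rho=0,
\label{ghd1}\ee
where at each $(t,x)$ the effective velocity $v$ is determined by
\be
v(\la)=\la+\int\vp(\la-\la')\bigl(v(\la)-v(\la')\bigr)\rho(d\la'),
\qquad \vp(\la):=\log\Bigl(1+\frac{g^2}{\la^2}\Bigr).
\label{ghd2}\ee

We shall prove three results. First, for arbitrary initial data with bounded moments, every limit point of $\rho^N$ is a global weak solution of (\ref{ghd1}), (\ref{ghd2}) (Theorem 4.5). Second, if $V=0$, then convergence of $\rho^N_0$ implies convergence of $\rho^N_t$ for all $t$ (Theorem 4.6). Third, for any $V$ and for local equilibrium data with a regular profile, $\rho^N_t$ converges almost surely, for all $t$, to a global smooth solution (Theorem 5.8).

The guiding idea is taken from Feh\'er and Ayadi \cite{FA}. Following \cite{KKS}, one solves a single moment map constraint in two gauges. This gives a Sutherland system and its Ruijsenaars dual as two models of one reduced phase space, related by a map that is automatically symplectic. We need the hyperbolic case, due to Ruijsenaars \cite{R} and to Feh\'er and Klim\v c\'\i k \cite{FK}. The Hamiltonian (\ref{H}) is the sum of one member from each of the two commuting families, so neither model solves the dynamics. We use the duality for static information instead. Computing the minors of one matrix in both gauges yields an averaged Bethe equation, valid at every point of the phase space. It gives a microscopic form of (\ref{ghd2}) in boxes so small that the force is negligible. This relation passes to the Euler scale because its quadratic term is of div-curl type. Finally, the symplectic property of the duality map converts Liouville's theorem into an entropy inequality, which identifies the limit.

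Several other ideas are borrowed. The variational analysis of Cauchy determinants goes back to Lax and Levermore \cite{LL}. Classical Bethe equations and free coordinates appear in \cite{DSY,DHY,Ag,Do}. Height functions were used by H\"ubner and Doyon \cite{HD} to prove well-posedness of the force-free hydrodynamic equations. Lemma 4.4 is a discrete form of the div-curl lemma of Murat and Tartar \cite{Ta}, akin to Zamolodchikov's factorization \cite{Za}; see \cite{FT} for compensated compactness in stochastic particle systems. The propagation bound in Lemma 4.3 is of the type found in \cite{MPPT}. Section 5 follows the relative entropy strategy of Dafermos \cite{Da} and Yau \cite{Y}, with the entropy proposed in \cite{Sp}.

Section 2 recalls the duality and fixes the notation. Section 3 contains the finite-dimensional estimates. The hydrodynamic equations are derived in Section 4, and local equilibrium is treated in Section 5. Section 6 lists what remains open. The global smooth solutions are constructed in an appendix.

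\section{Setting the stage for the Euler limit}

Consider $n$ particles with phase space $P_n=\{q_1<\dots<q_n\}\times\bR^n$. In the reduction picture, a point of $P_n$ is a unitary equivalence class of triples $(A,L,u)$, with $A$ positive definite, $L$ Hermitian and $u\in\bC^n$, subject to the constraint
\be
[L,A]=\ri g\,(uu^\dagger-A).
\ee
Diagonalizing $A$ gives $A=\diag(e^{-q_1},\dots,e^{-q_n})$ and the matrix (\ref{L}). Diagonalizing $L$ gives the second model. We quote the result from \cite{R} and \cite[Theorems 1 and 2]{FK}; the variables $q,\hat q,\hat p$ of \cite{FK} are our $-q/2,\,y/2,\,\la$.

\st{Theorem 2.1.} \emph{The eigenvalues $\la_1<\dots<\la_n$ of $L$ are simple. Put $\vp_{ab}:=\vp(\la_a-\la_b)$ for $a\ne b$ and $\vp_{aa}:=0$. In a suitable orthonormal eigenbasis $(\psi_a)$ of $L$, the matrix of $A$ is
\be
\hat A_{ab}=u_a\,\frac{\ri g}{\ri g+\la_a-\la_b}\,u_b,\qquad
u_a=\exp\Bigl(-\frac{y_a}2+\frac14\sum_b\vp_{ab}\Bigr).
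\ee
The map $(q,p)\mapsto(y,\la)$ is a diffeomorphism from $P_n$ onto $\bR^n\times\{\la_1<\dots<\la_n\}$, and $\sum dp_i\wedge dq_i=\sum d\la_a\wedge dy_a$.}
\medskip

For $V=0$ we have $H=\frac12\tr L^2$, so that $\la_a$ is constant and $dy_a/d\tau=\la_a$. We call this the \emph{isolated} flow. It obeys the Lax equation $dL/d\tau=[B,L]$, where $B$ is anti-Hermitian and $B_{jk}=\frac12\coth\bigl(\frac{q_j-q_k}2\bigr)L_{jk}$ for $j\neq k$ \cite{OP}. Along the isolated flow we therefore have
\be
\frac{d\mu_i}{d\tau}=J_{i-1}-J_i,\qquad
J_k(f):=-2\,\mathrm{Re}\sum_{i\le k<j}B_{ij}f(L)_{ji}.
\label{J}\ee
The $J_k$ are signed measures, $J_0=J_n=0$, and $\|J_k\|$ denotes the total variation. Test functions are always real.

Put $r_i:=q_{i+1}-q_i$ and $b_i:=1+|p_i|+1/r_i$, with $1/r_n:=0$ and $r_nJ_n:=0$. Let $e_k$ be the largest average of $b$ over an interval of indices containing $k$. Then $e_{k\pm1}\le2e_k$. The inequality between harmonic and arithmetic means gives $q_j-q_i\ge(j-i)/e_k$ for $i\le k<j$. For such indices it follows that
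\be
(1+q_j-q_i)|L_{ij}|\le\frac{Ce_k^2}{(j-i)^2},\quad
(1+q_j-q_i)^2|B_{ij}|\le\frac{Ce_k^4}{(j-i)^4},\quad
(1+r_k)^2\|J_k\|\le Ce_k^4.
\label{loc}\ee
The $\ell^m$ norm of any diagonal of a matrix is at most its Schatten $m$-norm, and $1/r_i\le C(1+|L_{i,i+1}|)$. With the Hardy-Littlewood maximal inequality we get
\be
\sum_ke_k^{m}\le C_m\sum_kb_k^{m}\le C_m'(n+\tr|L|^{m}),\qquad m\ge2.
\label{max}\ee

\st{Definition 2.2.} A sequence of initial data in $P_N$ is \emph{admissible} if
\be
\sup_N\int(x^2+\la^2)^m\,d\rho_0^N<\infty\qquad\hbox{for every }m\ge1.
\label{adm}\ee
By (\ref{loc}) and (\ref{max}), this is equivalent to the boundedness of $\frac1N\sum_i(|x_i|+|p_i|+1/r_i)^m$ for every $m$.
\medskip

The kernel $\vp$ is positive and even, it is convex and decreasing on $(0,\infty)$, and $\la\vp(\la)$ is bounded and continuous. Its Fourier transform is
\be
\hat\vp(k)=2\pi\int_0^ge^{-s|k|}\,ds .
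\label{FT}\ee
For finite signed measures on $\bR$ we write
\be
T\nu:=\vp*\nu,\quad \cE(\nu):=\int T\nu\,d\nu,\quad
K_h(\nu,\nu'):=\iint\bigl(h(\la)-h(\la')\bigr)\vp(\la-\la')\,\nu(d\la)\nu'(d\la').
\ee
The kernel of the antisymmetric form $K_h$ is set equal to zero on the diagonal. If $h\in C_c^\infty(\bR)$, then this kernel is continuous and vanishes at infinity. By (\ref{FT}), on measures with $\cE(|\nu|)<\infty$ the quantity $\cE(\nu)^{1/2}$ is a norm equivalent to that of $H^{-1/2}(\bR)$.

\st{Definition 2.3.} A \emph{weak solution} is a weakly continuous family of probability measures $\rho_t=dx\,\rho(t,x;d\la)$, $t\in\bR$, together with a function $v$, having the following properties. On bounded time intervals, each moment of $\rho_t$ is bounded and $v\in L^2(dt\,d\rho_t)$. Equation (\ref{ghd1}) holds in the sense of distributions. For almost every $(t,x)$, the function
\be
\sigma:=1-T\rho(t,x)
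\ee
is non-negative on $\bR$, and (\ref{ghd2}) holds $\rho(t,x)$-almost everywhere.
\medskip

If $T\rho\le1$, then $f\mapsto T(f\rho)$ is a contraction of $L^2(\rho)$ by Schur's test. Thus (\ref{ghd2}) makes sense, and it can be written as
\be
\sigma v+T(v\rho)=\la.
\label{ghd3}\ee
The difference $w$ of two solutions in $L^2(\rho)$ satisfies $\int\sigma w^2d\rho+\cE(w\rho)=0$. Hence $v$ is determined by $\rho$, and the system is closed.

\section{Bethe equations from the two models of the phase space}

In this section we work at an arbitrary point of $P_n$. The constants are independent of this point and of $n$.

\subsection{The minors of the dual Lax matrix}

For $I\subset\{1,\dots,n\}$ let $e^{-G(I)}$ be the corresponding principal minor of $\hat A$. Cauchy's determinant formula gives
\be
G(I)=\sum_{a\in I}y_a-\frac12\sum_{a\in I,\,b\notin I}\vp_{ab}.
\label{G}\ee
In the Sutherland gauge the same minor is given by the Cauchy-Binet formula,
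\be
e^{-G(I)}=\sum_{|I'|=|I|}\bigl|\det(\psi_a(i))_{a\in I,\,i\in I'}\bigr|^2\exp\Bigl(-\sum_{i\in I'}q_i\Bigr).
\label{CB}\ee
The squared determinants in (\ref{CB}) add up to $1$.

Take $\xi\in\bR$, let $k$ be the number of particles with $q_i<\xi$, and put $\Omega(\xi):=\sum_{i\le k}(q_i-\xi)$. Let $\Pi^\xi$ be the matrix, in the basis $(\psi_a)$, of the projection on the first $k$ coordinates. We introduce a random set $\cI_\xi$ of cardinality $k$ by
\be
\bP(\cI_\xi=I)=\bigl|\det(\psi_a(i))_{a\in I,\,i\le k}\bigr|^2 .
\ee
This is the determinantal process with kernel $\Pi^\xi$ \cite{HKPV}. In particular, for $a\ne b$,
\be
\bP(a\in\cI_\xi)=\theta^\xi_a:=\sum_{i\le k}|\psi_a(i)|^2,\qquad
\bP(a,b\in\cI_\xi)=\theta_a^\xi\theta_b^\xi-|\Pi^\xi_{ab}|^2 .
\label{dpp}\ee
Note also that $\sum_{a,b}|\Pi^\xi_{ab}|^2=k\le n$.

\st{Lemma 3.1.} \emph{Put $s_k:=q_1+\dots+q_k$. For all $I$ and $\xi$ we have $G(I)\ge s_{|I|}$ and}
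\be
G(I)-\xi|I|\ \ge\ \Omega(\xi)\ \ge\ \bE\bigl[G(\cI_\xi)-\xi|\cI_\xi|\bigr]-n.
\label{min}\ee

\st{Proof.} The largest exponential in (\ref{CB}) is $e^{-s_{|I|}}$, and $\Omega(\xi)=\min_l(s_l-l\xi)$. This gives the lower bounds on $G(I)$. Keeping only the term $I'=\{1,\dots,k\}$ in (\ref{CB}), we get $G(I)\le s_k-\log\bP(\cI_\xi=I)$ for $|I|=k$. The entropy of a random subset of $\{1,\dots,n\}$ is at most $n\log2$, whence the last inequality. \QED

\st{Lemma 3.2.} \emph{Put $z_a:=|y_a|+\frac12\sum_b\vp_{ab}+\log n$. Then, for $m\geq1$,}
\be
\sum_{a,b}\vp_{ab}\le4\sum_i|q_i|,\qquad
\sum_a|y_a|^m\le\sum_i|q_i|^m\le2\sum_az_a^m .
\label{maj}\ee

\st{Proof.} The full determinant gives $\sum_ay_a=s_n$. Averaging $G(I)\ge\Omega(0)$ over all subsets gives $\frac12s_n-\frac18\sum\vp_{ab}\ge\Omega(0)$, which is the first claim. Since $\sum_{a\in I}y_a\ge G(I)\ge s_{|I|}$, the vector $y$ is majorized by $q$, which implies the second. For the third, note that $e^{-s_k}\le\sum_{|I|=k}e^{-G(I)}$, a sum of at most $n^{\min(k,n-k)}$ terms. By (\ref{G}), both $-s_k$ and $s_n-s_{n-k}$ are then bounded by the sum of the $k$ largest $z_a$. Thus $q$ and $-q$ are weakly majorized by $z$. Apply the increasing convex function $s\mapsto\max(s,0)^m$. \QED

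The numbers $\vp_{ab}$ can be very large, since eigenvalues can be exponentially close. The next lemma involves only pairs separated by a cut in the spectrum, and averaging over the cut will remove the singularity. For $S\subset\{1,\dots,n\}$ and $\theta,\theta'\in\bR^n$ define
\be
X_S(\theta,\theta'):=\sum_{a\in S,\,b\notin S}\vp_{ab}\theta_a\theta_b',\qquad
\varepsilon_S(\xi):=n+\sum_{a\in S,\,b\notin S}\vp_{ab}|\Pi^\xi_{ab}|^2 .
\ee

\st{Lemma 3.3.} \emph{If $\cI'$ is any random subset and $\theta_a':=\bP(a\in\cI')$, then}
\be
\bE G(\cI'\cap S)-\bE G(\cI_\xi\cap S)+X_S(\theta'-\theta^\xi,\theta^\xi)\ge\xi\sum_{a\in S}(\theta'_a-\theta_a^\xi)-\varepsilon_S(\xi).
\label{ex}\ee

\st{Proof.} By (\ref{G}), $G(I)=G(I\cap S)+G(I\setminus S)+X_S(1_I,1_I)$. We may take $\cI'$ independent of $\cI_\xi$. Insert $I=(\cI'\cap S)\cup(\cI_\xi\setminus S)$ into (\ref{min}) and take the expectation, using (\ref{dpp}) on the right. The term $\bE G(\cI_\xi\setminus S)$ cancels, and (\ref{ex}) remains. \QED

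\subsection{The averaged Bethe equations}

\st{Proposition 3.4.} \emph{Let $h\in C_c^\infty(\bR)$ and $\Lambda:=1+q_n-q_1$. Then}
\be
\Bigl|\sum_ah(\la_a)y_a-\sum_iq_i\mu_i(h)-\frac12\sum_{i<j}K_h(\mu_i,\mu_j)\Bigr|\le C_h\,n\sqrt\Lambda .
\label{bethe}\ee

\st{Proof.} Fix $c\in\bR$ and take $S=\{a\,|\,\la_a>c\}$. We identify $\mu_i$ with the vector $(|\psi_a(i)|^2)_a$. Put $\xi_l:=q_1+l\sqrt\Lambda$ for $0\le l\le l_*:=\lceil\sqrt\Lambda\,\rceil$, and write
\[
\theta^l:=\theta^{\xi_l},\qquad\alpha_l:=\bE G(\cI_{\xi_l}\cap S).
\]
Then $\alpha_0=0$ and $\alpha_{l_*}=G(S)$. With sums over the $i$ for which $\xi_l\le q_i<\xi_{l+1}$, set
\[
d_l:=\sum_i\mu_i(S),\qquad Z_l:=\sum_iX_S\Bigl(\mu_i,\ \tfrac12\mu_i+\sum_{j<i}\mu_j\Bigr).
\]
Since $\vp\ge0$, we have
\[
X_S(\theta^{l+1}-\theta^l,\theta^l)\le Z_l\le X_S(\theta^{l+1}-\theta^l,\theta^{l+1}).
\]
Apply Lemma 3.3 with $(\xi,\cI')=(\xi_l,\cI_{\xi_{l+1}})$ and with $(\xi,\cI')=(\xi_{l+1},\cI_{\xi_l})$. This gives
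\[
\xi_ld_l-\varepsilon_S(\xi_l)\le\alpha_{l+1}-\alpha_l+Z_l\le\xi_{l+1}d_l+\varepsilon_S(\xi_{l+1}).
\]
Summation over $l$ yields
\be
\Bigl|G(S)+\sum_lZ_l-\sum_iq_i\mu_i(S)\Bigr|\le n\sqrt\Lambda+\sum_{l=0}^{l_*}\varepsilon_S(\xi_l).
\label{step}\ee
Now $G(S)=\sum_{a\in S}y_a-\frac12\sum_{i,j}X_S(\mu_i,\mu_j)$. For the step function $h_c=1_{(c,\infty)}$ we also have $X_S(\mu_i,\mu_j)-X_S(\mu_j,\mu_i)=K_{h_c}(\mu_i,\mu_j)$. Hence the expression on the left of (\ref{step}) is the one in (\ref{bethe}) for $h=h_c$. It remains to write $h=\int h'(c)h_c\,dc$ and to observe that
\[
\int|h'(c)|\,\varepsilon_S(\xi)\,dc\le n\|h'\|_1+\|h'\|_\infty\sum_{a,b}|\la_a-\la_b|\,\vp_{ab}|\Pi^\xi_{ab}|^2\le C_hn .
\]
\QED

The microscopic counterpart of the difference of the two sides of (\ref{ghd2}) is
\be
D_i:=p_i\mu_i(h)+r_iJ_i(h)-\mu_i(\la h)-\tfrac12K_h(J_{i-1}+J_i,\mu_i).
\label{D}\ee

\st{Corollary 3.5.} \emph{Along the isolated flow,}
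\be
\Bigl|\int_0^\ell\sum_{i=1}^nD_i\,d\tau\Bigr|\le C_h\,n\bigl(\sqrt{\Lambda(0)}+\sqrt{\Lambda(\ell)}\,\bigr).
\ee

\st{Proof.} The derivative of $\sum h(\la_a)y_a$ is $\sum\mu_i(\la h)$. By (\ref{J}), the derivative of $\sum q_i\mu_i(h)$ is $\sum(p_i\mu_i(h)+r_iJ_i(h))$, and that of $\sum_{i<j}K_h(\mu_i,\mu_j)$ is $-\sum K_h(J_{i-1}+J_i,\mu_i)$. Thus the expression estimated in (\ref{bethe}) has derivative $-\sum D_i$. \QED

\section{Derivation of the hydrodynamic equations}

We now return to the Hamiltonian (\ref{H}) and fix admissible initial data. All estimates are uniform for $t$ in a bounded interval. Theorem 4.5 will follow from four lemmas.

\subsection{Compactness and the density constraint}

The empirical current is defined by
\be
\cJ^N_t:=\frac1N\sum_ip_i\,\delta_{x_i}(dx)\,\mu_i(d\la)+\sum_{k<N}1_{(x_k,x_{k+1})}(x)\,dx\,J_k(d\la).
\ee

\st{Lemma 4.1.} \emph{The bounds (\ref{adm}) hold at time $t$, locally uniformly in $t$. Every subsequence has a further subsequence along which $\rho^N_t\to\rho_t$ weakly, locally uniformly in $t$, and $dt\,\cJ^N_t$ converges vaguely to $\cJ=v\,dt\,\rho_t$. On bounded time intervals, $v\in L^2(dt\,d\rho_t)$ and the $x$-marginal of $\rho_t$ is bounded in $L^3(\bR)$. The limit satisfies (\ref{ghd1}).}

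\st{Proof.} With $\mathbf F:=\diag(F(x_i))$, the equations of motion give $dL/dt=N[B,L]+\mathbf F$. Hence
\[
\frac d{dt}\rho^N_t(x^{2m}+\la^{2m})=2m\,\rho_t^N\bigl(x^{2m-1}\la+F(x)\la^{2m-1}\bigr).
\]
Gronwall's lemma gives the moment bounds, and also shows that the motion exists for all times. By (\ref{max}), $\sum_ke_k^m\le C_mN$. By (\ref{loc}), the total variation of $\cJ^N_t$ is bounded.

Let $f\in C_c^\infty(\bR)$. In the basis $(\psi_a)$, the derivative of $f(L)$ in the direction $\mathbf F$ is obtained by multiplying $\mathbf F_{ab}$ by the divided difference of $f$ at $\la_a,\la_b$. In Hilbert-Schmidt norm it differs from $\mathbf Ff'(L)$ by at most $\|f''\|_\infty\|[L,\mathbf F]\|_{\rm HS}$. This is $O(N^{-1/2})$, by (\ref{loc}) and the Lipschitz bound on $F$. Thus
\be
\frac d{dt}\mu_i(f)=N(J_{i-1}-J_i)(f)+F(x_i)\mu_i(f')+O(N^{-1/2}).
\label{bal}\ee
For $\chi\in C_c^\infty(\bR)$, summation by parts gives
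\[
\frac d{dt}\rho_t^N(\chi f)=\cJ^N_t(\chi'f)+\rho_t^N(\chi Ff')+O(N^{-1/2}).
\]
This proves equicontinuity in $t$, hence compactness, and (\ref{ghd1}) with $\cJ$ in place of $v\rho$.

For $\Phi\in C_c^\infty(\bR^3)$ put $\Phi_i:=\Phi(t,x_i,L)$. By (\ref{J}) and (\ref{loc}),
\[
\cJ^N_t(\Phi)=\frac1N\sum_ip_i(\Phi_i)_{ii}-\frac2N\,\mathrm{Re}\sum_{i<j}(q_j-q_i)B_{ij}(\Phi_i)_{ji}+O(N^{-1}).
\]
Since $\frac1N\sum_{i,j}|(\Phi_i)_{ji}|^2=\rho^N_t(\Phi^2)$, the Cauchy-Schwarz inequality bounds this by $C\rho_t^N(\Phi^2)^{1/2}+O(N^{-1})$, with $C$ independent of $\Phi$. Hence $\cJ=v\,dt\,\rho_t$ with $v\in L^2$.

Finally, consider the function equal to $1/r_k$ on $(x_k,x_{k+1})$ and to zero outside $[x_1,x_N]$. Its primitive is within $1/N$ of the distribution function of the $x_i$. The integral of its cube is $\frac1N\sum r_k^{-2}\le C$. \QED

Until Theorem 4.5 we work along such a subsequence. We introduce the height function
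\be
m_t(x):=\rho_t\bigl((-\infty,x)\times\,\cdot\,\bigr),
\ee
which is a measure in the variable $\la$. It is the weak limit of $\frac1N\sum_a\theta^{Nx}_a\delta_{\la_a}$. Truncating $\vp$ in the first inequality of (\ref{maj}), we find that $\cE(m_t(\infty))<\infty$. In particular, $m_t(\infty)$ has no atoms.

\st{Lemma 4.2.} \emph{Suppose that $t=t'$ or that $V=0$. Then $\nu:=m_{t'}(x')-m_t(x)$ satisfies
\be
\bigl(x'-x-(t'-t)\la-T\nu\bigr)\,\nu\ge0
\label{mono}\ee
as a measure. For any $V$, any $t$ and almost every $x$, we have $T\rho(t,x)\le1$ on $\bR$.}

\st{Proof.} In either case the two configurations have the same eigenvalues, and their functions (\ref{G}) differ by $N(t'-t)\sum_{a\in I}\la_a$. Take $\xi=Nx$ in the first configuration and $\xi'=Nx'$ in the second. Let $\delta\theta$ be the second of the corresponding vectors (\ref{dpp}) minus the first. Apply Lemma 3.3 to each configuration, with the random set of the other one as $\cI'$. Adding the results gives
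\[
X_S(\delta\theta,\delta\theta)\le N\sum_{a\in S}\bigl(x'-x-(t'-t)\la_a\bigr)\delta\theta_a+\varepsilon_S(\xi)+\varepsilon'_S(\xi').
\]
Choose $S=\{a\,|\,c\le\la_a<c+\epsilon\}$ and integrate against $f(c)\,dc/(\epsilon N^2)$, where $0\le f\in C_c(\bR)$. On the left there appears the kernel
\[
\vp(\la-\la')\,\frac1\epsilon\int f(c)\,1\{\la\in[c,c+\epsilon),\ \la'\notin[c,c+\epsilon)\}\,dc .
\]
It is bounded and continuous. The error terms are therefore $O(1/N)$, and we can let $N\to\infty$. As $\epsilon\to0$, the kernel tends to $f(\la)\vp(\la-\la')$ off the diagonal and is dominated by $\|f\|_\infty\vp$. Since $|\nu|\le m_t(\infty)$, dominated convergence gives (\ref{mono}).

Now let $t=t'$ and $x<x'$. Then $\nu\ge0$, and $T\nu\le x'-x$ holds $\nu$-almost everywhere. By lower semicontinuity it holds on the support of $\nu$. On each complementary interval $T\nu$ is convex. It is continuous up to the finite endpoints, by monotone convergence, and tends to zero at an infinite endpoint. Thus $T\nu\le x'-x$ on $\bR$. For almost every $x$, the measure $\nu/(x'-x)$ tends weakly to $\rho(t,x)$ as $x'\downarrow x$. The lower semicontinuity of $\vp$ gives the last claim. \QED

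\subsection{The effective velocity}

Fix $h\in C_c^\infty(\bR)$ and $\chi\in C_c^\infty(\bR^2)$. We call an antisymmetric kernel, and the associated bilinear form, \emph{elementary} if it is a finite sum of products $f_1(\la)f_2(\la')$ with $f_1,f_2\in C_c^\infty(\bR)$. The kernel of $K_h$ is a uniform limit of elementary ones.

\st{Lemma 4.3.} \emph{Along the flow of (\ref{H}), the quantities (\ref{D}) satisfy}
\be
\lim_{N\to\infty}\frac1N\int\sum_i\chi(t,x_i)D_i\,dt=0.
\label{one}\ee

\st{Proof.} Fix a large integer $n$ and put $\ell:=n^{3/4}$, $M:=n^{1/100}$. We let $N\to\infty$ first and $n\to\infty$ afterwards. Divide the labels into blocks of $n$ consecutive ones. Divide the relevant range of $\tau$ into intervals of length $\ell$. This gives $O(N^2/(n\ell))$ boxes. The expression in (\ref{one}) is $N^{-2}$ times the sum of the integrals $\int\sum_i\chi D_i\,d\tau$ over the boxes.

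\emph{Step 1: most boxes are good.} Call a box good if its block is complete, if $e_i\le M$ throughout the box, and if at its initial time the block lies in $|x|\le\sqrt M$ and has length at most $nM$ in the variable $q$. The equations of motion give $\sum_i|db_i/d\tau|^m\le C_mN$ for all $m$. On each time interval it follows that $\sum_i\sup_\tau b_i^m\le C_m\ell N$. The maximal inequality, applied to $\sup_\tau b_i$, gives the same bound for $\sup_\tau e_i$. So the condition on $e_i$ fails for a fraction $O(n\ell M^{-200})$ of the boxes. As the particles are ordered, the other conditions fail for a fraction $O(M^{-1/2}+n/N)$. Since $|D_i|\le Ce_i^4$, the Cauchy-Schwarz inequality shows that the bad boxes do not contribute in the limit.

\emph{Step 2: isolating a good block.} Let the $n$ particles of a good box evolve from its initial time by their own isolated flow, and mark the resulting quantities by a tilde. By (\ref{loc}), the conserved norm $\|\tilde L\|$ is at most $CM^2$. Hence $|\tilde p_i|\le CM^2$, and for some $\kappa=cM^{-2}$ we have in both systems
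\be
|q_i-q_j|\ge\kappa|i-j|\qquad\hbox{whenever $i$ belongs to the block.}
\label{sep}\ee
By Corollary 3.5,
\be
\int\sum_i\tilde D_i\,d\tau=O\bigl(n\sqrt{nM}\,\bigr)=o(n\ell).
\label{iso}\ee

\emph{Step 3: comparison of the trajectories.} Let $d_i$ be the distance from $i$ to the integers outside the block, and put $\Delta_i:=|q_i-\tilde q_i|+|p_i-\tilde p_i|$. For large $N$, the external force $F(x_i)/N$ is at most $e^{-\kappa n}$ in modulus. Since $|U'(r)|+|U''(r)|\le Cr^{-4}e^{-|r|/2}$, (\ref{sep}) gives
\[
\frac{d\Delta_i}{d\tau}\le C\kappa^{-4}\Bigl(\Delta_i+\sum_{j\ne i}\frac{e^{-\kappa|i-j|/2}}{|i-j|^4}\,\Delta_j+e^{-\kappa d_i/2}\Bigr),
\]
where $j$ runs over the block. Gronwall's lemma for $\max_ie^{\kappa d_i/2}\Delta_i$ yields
\[
\Delta_i\le\exp(C\kappa^{-4}\ell-\kappa d_i/2).
\]
We have $\kappa^{-4}\ell=O(n^{0.83})$. On the \emph{core} $\{i\,|\,d_i\ge n^{0.9}\}$ we have $\kappa d_i\ge cn^{0.88}$, and so $\Delta_i\le e^{-\sqrt n}$ for large $n$.

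\emph{Step 4: comparison of the observables.} Let $E:\bC^n\to\bC^N$ keep the coordinates in the core and annihilate the others. The entries of $LE-E\tilde L$ with both indices in the core are exponentially small. Its other non-zero entries couple the core to its complement and are $O(\kappa^{-2}|i-j|^{-2})$. Hence $\|LE-E\tilde L\|_{\rm HS}\le CM^4$. Expansion in eigenbases of $L$ and $\tilde L$ shows that
\[
\|f(L)E-Ef(\tilde L)\|_{\rm HS}\le C\|f'\|_\infty M^4,\qquad f\in C_c^\infty(\bR).
\]
Summing over the block, we obtain
\[
\sum_k|\mu_k(f)-\tilde\mu_k(f)|\le C_f(M^4\sqrt n+n^{0.9})\le C_f'n^{0.9}.
\]
In both systems, the coefficient of $f(L)_{ji}$ in $J_k(f)$ and in $r_kJ_k(f)$ is $O(M^8(j-i)^{-4})$. If $i$ and $j$ lie in the core, then the two coefficients are exponentially close. Treating these pairs by the Cauchy-Schwarz inequality and the others by the trivial bound, we get
\[
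\sum_k\bigl(|J_k(f)-\tilde J_k(f)|+|r_kJ_k(f)-\tilde r_k\tilde J_k(f)|\bigr)\le C_fM^8(M^4\sqrt n+n^{0.9}).
\]
Thus, if $K_h$ is replaced in (\ref{D}) by an elementary form, then $\sum_i|D_i-\tilde D_i|=O(n^{0.98})$.

A replacement with uniform error $\epsilon$ in the kernel costs at most $\epsilon\sum_k(\|J_k\|+\|\tilde J_k\|)$. By (\ref{loc}) and (\ref{max}), $\sum_k\|\tilde J_k\|\le C(n+\tr\tilde L^4)$. This trace is conserved. At the initial time of the interval, the matrices $\tilde L$ are disjoint diagonal blocks of $L$, so their traces $\tr\tilde L^4$ add up to at most $\tr L^4\le CN$. The replacement therefore costs $O(\epsilon)$ in (\ref{one}), uniformly in $n$.

The oscillation of $\chi(t,x_i)$ on a good box tends to zero as $N\to\infty$. The claim now follows from (\ref{iso}), by letting $N\to\infty$, $n\to\infty$ and $\epsilon\to0$ in this order. \QED

We write $\cJ(t,x):=v\rho(t,x)$. By Lemma 4.1 and H\"older's inequality, the total masses of $\rho(t,x)$ and $|\cJ(t,x)|$ belong locally to $L^3$ and $L^{3/2}$, respectively.

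\st{Lemma 4.4.} \emph{We have}
\be
\lim_{N\to\infty}\frac1{2N}\int\sum_i\chi(t,x_i)K_h(J_{i-1}+J_i,\mu_i)\,dt=\iint\chi\,K_h\bigl(\cJ(t,x),\rho(t,x)\bigr)\,dx\,dt .
\ee

\st{Proof.} Both sides are continuous under uniform approximation of the kernel, uniformly in $N$. So we may replace $K_h$ by an elementary form $K$. Choose $\omega\in C_c^\infty(-1,1)$ with $\omega(0)=1$ and put
\[
\phi(t,x,x'):=\chi(t,x)\,\omega\Bigl(\frac{x'-x}\epsilon\Bigr),\qquad
W:=\frac1{N^2}\sum_{i<j}\phi_{ij}K(\mu_i,\mu_j),
\]
where $\phi_{ij}:=\phi(t,x_i,x_j)$. We differentiate $W$ by means of (\ref{bal}), using for fixed $j$ and for fixed $i$, respectively,
\begin{align*}
\sum_{i<j}\phi_{ij}(J_{i-1}-J_i)&=\sum_{i<j}(\phi_{i+1,j}-\phi_{ij})J_i-\phi_{jj}J_{j-1},\\
\sum_{j>i}\phi_{ij}(J_{j-1}-J_j)&=\sum_{i\le j<N}(\phi_{i,j+1}-\phi_{ij})J_j+\phi_{ii}J_i .
\end{align*}
Since $W$ has compact support in time, the result is
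\begin{multline*}
\frac1N\int\sum_i\chi(t,x_i)K(J_{i-1}+J_i,\mu_i)\,dt\\
=\int dt\iint_{x<x'}\Bigl(\partial_x\phi\,K\bigl(\cJ_t^N(dx),\rho_t^N(dx')\bigr)+\partial_{x'}\phi\,K\bigl(\rho_t^N(dx),\cJ_t^N(dx')\bigr)\Bigr)+R.
\end{multline*}
The remainder $R$ comes from $\partial_t\phi$ and from the last two terms of (\ref{bal}). It is bounded by a constant times the time integral of $(\rho_t^N\otimes\rho_t^N)\{|x-x'|\le\epsilon\}$. Hence it vanishes when $N\to\infty$ and then $\epsilon\to0$.

In the main terms we integrate first against $\rho_t^N$. This measure converges locally uniformly in $t$, and its limit has no atoms in $x$. The resulting functions of the remaining variables thus converge uniformly to continuous functions of compact support. We can therefore replace $\rho^N,\cJ^N$ by $\rho,\cJ$ in the limit. Finally, $-\epsilon^{-1}\omega'(s/\epsilon)1_{s>0}$ is an approximate identity. By the $L^3$ and $L^{3/2}$ bounds, the main terms tend as $\epsilon\to0$ to
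\[
\iint\chi\bigl(K(\cJ,\rho)-K(\rho,\cJ)\bigr)\,dx\,dt=2\iint\chi K(\cJ,\rho)\,dx\,dt .
\]
\QED

\st{Theorem 4.5.} \emph{For any admissible initial data, the sequence $\rho^N$ generated by (\ref{H}) is relatively compact for weak convergence, locally uniformly in $t\in\bR$. Every limit point is a weak solution of (\ref{ghd1}), (\ref{ghd2}).}

\st{Proof.} After Lemmas 4.1 and 4.2, only (\ref{ghd2}) is left. By (\ref{loc}),
\[
\frac1N\sum_i\chi(t,x_i)\bigl(p_i\mu_i(h)+r_iJ_i(h)\bigr)=\cJ^N_t(\chi h)+O(N^{-1}).
\]
Lemmas 4.3 and 4.4 then show that, for almost every $(t,x)$,
\be
\cJ(h)-\rho(\la h)-K_h(\cJ,\rho)=0 .
\label{clo}\ee
Since $T\rho\le1$ and $v\in L^2(\rho)$, we may split the kernel and write
\[
K_h(v\rho,\rho)=\int h\,\bigl(vT\rho-T(v\rho)\bigr)\,d\rho .
\]
Letting $h$ run over a countable dense set, we obtain (\ref{ghd3}). \QED

\subsection{Convergence in the absence of the field}

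\st{Theorem 4.6.} \emph{Let $V=0$. If the initial data are admissible and $\rho_0^N\to\rho_0$ weakly, then $\rho^N$ converges to a weak solution that depends only on $\rho_0$.}

\st{Proof.} Fix $(t,x)$. Consider two limit points, possibly arising from different sequences with the same $\rho_0$. Their height functions at $(t,x)$ have the form $\theta\nu$ and $\theta'\nu$, with $\nu:=m_0(\infty)$. For rational $z$ write $m_0(z)=\theta_z\nu$. Put
\[
Y:=x-t\la-T(\theta\nu),\qquad Y':=x-t\la-T(\theta'\nu),\qquad Y_z:=z-Tm_0(z).
\]
For $\nu$-almost every $\la$ we have $T\nu(\la)<\infty$, so that $z\mapsto Y_z(\la)$ is a continuous map of $\bR$ onto $\bR$. If $Y'(\la)<Y(\la)$, we can thus find a rational $z$ with $Y'<Y_z<Y$ at $\la$. Outside a $\nu$-null set, (\ref{mono}) then gives $\theta'\le\theta_z\le\theta$ at $\la$. The same holds with the two limit points interchanged. Consequently
\[
0\le\int(Y-Y')(\theta-\theta')\,d\nu=-\cE\bigl((\theta-\theta')\nu\bigr).
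\]
Hence the height functions coincide, and Theorem 4.5 finishes the proof. \QED

\section{Local equilibrium and the hydrodynamic limit}

In the presence of the field the eigenvalues move, and (\ref{mono}) is no longer available for $t\ne t'$. We identify the limit through the entropy instead.

\subsection{Regular profiles and local equilibrium}

For a state of the form $\rho=\eta\sigma\,dx\,d\la$, with $\sigma=1-T\rho\ge0$, we call $\eta$ the occupation function. The negative of the entropy is
\be
\cH(\rho):=\iint\eta(\log\eta-1)\,\sigma\,dx\,d\la .
\ee
Every bounded $\eta\ge0$ determines a strictly positive $\sigma$, and hence $\rho$ (see Appendix A.1).

\st{Definition 5.1.} A probability density $\bar\rho=\bar\eta\bar\sigma$ on $\bR^2$ is a \emph{regular profile} if $\bar\eta$ is a Schwartz function of the form
\be
\bar\eta=\exp\bigl(-\beta(\la^2/2+V(x))+\gamma(x,\la)\bigr),
\label{reg}\ee
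where $\beta\ge0$ is a constant and each derivative of $\gamma$ of positive order is bounded.
\medskip

The function $\gamma$ need not be small or bounded. The following result is proved in Appendix A.

\st{Proposition 5.2.} \emph{Every regular profile $\bar\rho_0$ is the initial value of a smooth solution $(\bar\rho,\bar v)$ of (\ref{ghd1}), (\ref{ghd2}) defined for all $t\in\bR$. It satisfies
\be
(\partial_t+\bar v\,\partial_x+F\partial_\la)\bar\eta=0,
\label{tr}\ee
and $\cH(\bar\rho_t)$ is constant. On bounded time intervals, $\bar\rho_t$ is a regular profile with the same $\beta$ and uniform bounds, and $\bar\sigma$ is bounded below by a positive constant. The functions $1-\bar\sigma$ and $\bar v-\la$, with all their derivatives in $x$ and $\la$, are bounded and decay faster than any power of $x$.}

\st{Definition 5.3.} Consider random initial data on a common probability space, with densities $\cP_N$ with respect to $dq\,dp$ on $P_N$. They are in \emph{local equilibrium} with profile $\bar\rho_0$ if, almost surely, they are admissible, $\rho_0^N\to\bar\rho_0$ weakly, and
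\be
\limsup_{N\to\infty}\frac1N\log\cP_N(q,p)\le\cH(\bar\rho_0).
\label{le}\ee

Condition (\ref{le}) requires the data to be spread over as much phase space volume as the entropy of the profile prescribes. Examples are given in and after Proposition 5.5.

\subsection{The entropy in the dual model}

The empirical measure of the dual variables is
\be
\hat\rho^N:=\frac1N\sum_a\delta_{(y_a/N,\,\la_a)}.
\ee
By Lemma 3.2, its moments are bounded for any admissible sequence.

\st{Lemma 5.4.} \emph{Take an admissible sequence of configurations with $\rho^N\to\rho$ and $\hat\rho^N\to\hat\eta\,dy\,d\la$. Assume that
\be
\lim_{R\to\infty}\limsup_{N\to\infty}\frac1{N^2}\sum_{a,b}\vp_{ab}\,1\{\vp_{ab}>R\}=0.
\label{ui}\ee
Let $m$ be the height function of $\rho$. Then, for every $x$,
\be
m(x)(d\la)=\Bigl(\int_{-\infty}^{Y(x,\la)}\hat\eta(y,\la)\,dy\Bigr)d\la,\qquad Y(x,\cdot):=x+\tfrac12Tm(\infty)-Tm(x).
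\label{free}\ee
Moreover, $\rho$ has the occupation function $\hat\eta(Y(x,\la),\la)$, and $\cH(\rho)=\iint\hat\eta(\log\hat\eta-1)$.}

\st{Proof.} Put $\xi=Nx$. For $\theta\in[0,1]^N$ define
\[
G_\xi(\theta):=\sum_a(y_a-\xi)\theta_a-\frac12\sum_{a,b}\vp_{ab}\theta_a(1-\theta_b).
\]
This is the mean of $G(I)-\xi|I|$ when the labels are put into $I$ independently with probabilities $\theta_a$. Thus $G_\xi\ge\Omega(\xi)$. On the other hand, (\ref{min}), (\ref{dpp}) and (\ref{ui}) give
\[
G_\xi(\theta^\xi)\le\Omega(\xi)+N+\frac12\sum_{a,b}\vp_{ab}|\Pi^\xi_{ab}|^2=\Omega(\xi)+o(N^2).
\]
Along a subsequence, $\frac1N\sum_a\theta_a^\xi\delta_{(y_a/N,\la_a)}$ tends to a measure $\vartheta\hat\eta\,dy\,d\la$ with $0\le\vartheta\le1$ and with $\la$-marginal $m(x)$. For a continuous $\zeta:\bR^2\to[0,1]$ and $0<s<1$, compare $\theta^\xi$ with the vector having the components $(1-s)\theta_a^\xi+s\zeta(y_a/N,\la_a)$. The moment bounds and (\ref{ui}) allow us to pass to the limit in $N^{-2}G_\xi$. Dividing by $s$ and letting $s\to0$, we get
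\[
\iint\bigl(y-Y(x,\la)\bigr)(\zeta-\vartheta)\,\hat\eta\,dy\,d\la\ge0 .
\]
By approximation, this holds also when $\zeta$ is the indicator function of $\{y<Y\}$. The integrand is then non-positive, so that $\vartheta\hat\eta=\zeta\hat\eta$ almost everywhere. This proves (\ref{free}).

By Lemma 4.2, for almost every $\la$ the function $Y(\cdot,\la)$ is a non-decreasing Lipschitz map of $\bR$ onto $\bR$, with derivative $\sigma$. The other claims follow by the substitution $y=Y(x,\la)$. \QED

\st{Proposition 5.5.} \emph{Local equilibrium data exist for every regular profile $\bar\rho_0$.}

\st{Proof.} Let $\bar m$ be the height function of $\bar\rho_0$ and form $\bar Y$ as in (\ref{free}). The relation $\hat\eta(\bar Y(x,\la),\la)=\bar\eta_0(x,\la)$ defines a probability density $\hat\eta$, and $\bar m$ satisfies (\ref{free}). Draw the $N$ points $(y_a/N,\la_a)$ as the first terms of an independent sequence with this density. Order them by $\la_a$ and apply the inverse of the duality map. By Theorem 2.1,
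\[
\cP_N=N!\,N^{-N}\prod_a\hat\eta(y_a/N,\la_a).
\]
The law of large numbers gives (\ref{le}) and the convergence of $\hat\rho^N$. The $\la$-marginal of $\hat\eta$ is bounded, so $\vp(\la-\la')$ has moments of all orders. By the strong law for U-statistics, $N^{-2}\sum\vp_{ab}^m$ is almost surely bounded for each $m$. This gives (\ref{ui}) and, by Lemma 3.2, admissibility.

By Lemma 5.4, the height function $m$ of any limit point of $\rho_0^N$ also satisfies (\ref{free}), and $m(\infty)=\bar m(\infty)$. For each $x$ we thus have $(Y-\bar Y)(m-\bar m)\ge0$ and $Y-\bar Y=-T(m-\bar m)$. Integration gives $\cE(m-\bar m)\le0$, that is, $m=\bar m$. \QED

Consider also a local Gibbs density $Z_N^{-1}\exp(-N\rho_0^N(W))$, with $W(x,\la)$ continuous and of polynomial growth. Restricting the integral $Z_N$ to the typical configurations of the preceding proof gives $\log Z_N\ge-N(\bar\rho_0(W)+\cH(\bar\rho_0))-o(N)$. For such densities, (\ref{le}) is therefore a consequence of the other two conditions of Definition 5.3.

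\st{Lemma 5.6.} \emph{For local equilibrium data, almost surely, every limit point $\rho$ of $\rho^N$ has the following property. For almost every $t$, the state $\rho_t$ has an occupation function and $\cH(\rho_t)\le\cH(\bar\rho_0)$.}

\st{Proof.} Fix $t$. Let $R_N\ge0$ be functions on $P_N$ with $\int R_N\,dq\,dp\le e^{cN}$, and write $R_N(t)$ for their values at the time $t$. By Liouville's theorem, the ratio of $R_N(t)$ to the initial value of $\cP_N$ has expectation at most $e^{cN}$. Markov's inequality, the Borel-Cantelli lemma and (\ref{le}) give
\be
\limsup_{N\to\infty}\frac1N\log R_N(t)\le c+\cH(\bar\rho_0)\qquad\hbox{almost surely.}
\label{liou}\ee
We make two choices of $R_N$. In both, Theorem 2.1 allows us to integrate in the dual variables.

First take $R_N=\exp\sum_a\Gamma(y_a/N,\la_a)$, where $\Gamma+|y|+|\la|$ runs over a countable uniformly dense subset of $C_c(\bR^2)$. Its integral is $(Nc)^N/N!\le e^{cN}$, with $c=\iint e^\Gamma$. Thus any limit point $\hat\rho$ of $\hat\rho_t^N$ obeys $\hat\rho(\Gamma)-\iint e^\Gamma\le\cH(\bar\rho_0)$. By the variational formula for the entropy,
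\be
\hat\rho=\hat\eta\,dy\,d\la,\qquad\iint\hat\eta(\log\hat\eta-1)\le\cH(\bar\rho_0).
\label{ent}\ee

Next put $\omega_a:=\log_+\bigl(1/(N(\la_{a+1}-\la_a))\bigr)$ and take
\[
R_N=\exp\Bigl(\frac12\sum_{a<N}\omega_a-\sum_a\bigl(|y_a|/N+|\la_a|\bigr)\Bigr).
\]
Bound $e^{\omega_a/2}$ by $1+e^{\omega_a/2}1\{\omega_a>0\}$ and expand the product. In a term with $k$ selected gaps, integration over their upper endpoints gives at most $(2/N)^k$. The other $\la_a$ are ordered and give at most $2^{N-k}/(N-k)!$. The $y_a$ give $(2N)^N$. Altogether $\int R_N\le(8e)^N$. By (\ref{liou}) and the moment bounds, $\sum_a\omega_a\le CN$ at time $t$, with an almost surely finite $C$. The inequality between arithmetic and geometric means yields
\[
\vp_{a,a+d}\le C+2\log\frac Nd+\frac2d\sum_{a\le b<a+d}\omega_b .
\]
For small $\delta$, the pairs with $d\le\delta N$ contribute $O(N^2\delta\log(1/\delta))$ to $\sum\vp_{ab}$. For the other pairs, $\vp_{a,a+d}$ is bounded independently of $N$. This proves (\ref{ui}).

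By Fubini's theorem, almost surely these conclusions hold for almost every $t$. Given a limit point $\rho$ and such a $t$, pass to a further subsequence on which $\hat\rho^N_t$ converges. Then combine (\ref{ent}) with Lemma 5.4. \QED

\subsection{Identification of the limit}

\st{Lemma 5.7.} \emph{Let $\bar\rho$ be as in Proposition 5.2, and let $\rho$ be a weak solution with $\rho_0=\bar\rho_0$. If $\rho$ has the property stated in Lemma 5.6, then $\rho=\bar\rho$.}

\st{Proof.} Write $\bar\cJ=\bar v\bar\rho$, $\delta\rho=\rho-\bar\rho$ and $\delta\cJ=v\rho-\bar\cJ$. Introduce
\[
\Theta:=\log\bar\eta+T\bar\eta,\qquad h:=\frac{\partial_x\log\bar\eta}{\bar\sigma},\qquad Q(t):=\int\cE(\delta\rho(t,x))\,dx .
\]
The function $Q$ is bounded, because $T\rho$ and $T\bar\rho$ take values in $[0,1]$.

\emph{Step 1: the entropy controls $Q$.} Put $f:=T\delta\rho=\bar\sigma-\sigma$, so that $|f|\le1$. The definitions and Young's inequality give
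\begin{align*}
\cH(\rho_t)-\cH(\bar\rho_t)-\iint\Theta\,\delta\rho&=\iint\Bigl(\rho\log\frac\eta{\bar\eta}-\rho+\bar\eta\sigma\Bigr)\\
&\ge\iint\bigl((\rho-\bar\eta\sigma)f-\bar\eta\sigma(e^f-1-f)\bigr).
\end{align*}
Here $\rho-\bar\eta\sigma=\delta\rho+\bar\eta f$ and $\sigma(e^f-1-f)\le f^2$. So the last integral is at least $Q(t)$. Since $\cH(\rho_t)\le\cH(\bar\rho_t)$, we obtain
\be
Q(t)\le-\iint\Theta\,\delta\rho\qquad\hbox{for almost every }t.
\label{Q1}\ee

\emph{Step 2: the evolution of the right-hand side.} By (\ref{tr}) and (\ref{ghd3}),
\[
\partial_x\Theta=\bar\sigma h+T(h\bar\rho),\qquad(\partial_t+F\partial_\la)\Theta=-(\la-T\bar\cJ)h-T(h\bar\cJ).
\]
At fixed $(t,x)$ the function $h$ is bounded in $\la$, so both solutions satisfy (\ref{clo}) with this $h$. Subtracting the two relations, we find
\begin{align*}
\delta\cJ(\partial_x\Theta)+\delta\rho\bigl((\partial_t+F\partial_\la)\Theta\bigr)&=\delta\cJ(h)-\delta\rho(\la h)-K_h(\delta\cJ,\bar\rho)-K_h(\bar\cJ,\delta\rho)\\
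&=K_h(\delta\cJ,\delta\rho).
\end{align*}
The function $\Theta$ and its first derivatives grow polynomially. The bounds in Definition 2.3 thus permit its use as a test function in (\ref{ghd1}), and we get
\be
\iint\Theta\,\delta\rho\,\Big|_t=\int_0^t\!\int K_h(\delta\cJ,\delta\rho)\,dx\,dt' .
\label{Q2}\ee

\emph{Step 3: the quadratic term.} For measures whose total variations have finite energy, the estimate
\be
|K_a(\nu,\nu')|\le C\,\cE(\nu)^{1/2}\cE(\nu')^{1/2}
\label{com}\ee
holds if $a(\la)$ is bounded and Lipschitz, since multiplication by $a$ is then bounded on $H^{-1/2}$. It holds for $a(\la)=\la$ as well, since $|\hat\vp'|\le g\hat\vp$ by (\ref{FT}). By Proposition 5.2, it therefore holds for $a=\bar v$ and for the bounded Lipschitz function
\[
a=h_0:=h-\beta F=\bigl(\beta F(1-\bar\sigma)+\partial_x\gamma\bigr)/\bar\sigma,
\]
uniformly in $x$ and locally uniformly in $t$. Note that $K_h=K_{h_0}$.

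Put $\nu:=(v-\bar v)\rho$, so that $\delta\cJ=\nu+\bar v\,\delta\rho$. By Schur's test, $\cE(|\nu|)<\infty$. Subtracting the two equations (\ref{ghd3}) gives, $\rho$-almost everywhere,
\[
\sigma(v-\bar v)+T\nu=\bar v\,T\delta\rho-T(\bar v\,\delta\rho).
\]
We integrate against $\nu$ and use $\sigma\ge0$. This yields $\cE(\nu)\le K_{\bar v}(\nu,\delta\rho)$, hence $\cE(\nu)\le C\cE(\delta\rho)$. Symmetrization shows that $K_{h_0}(\bar v\,\delta\rho,\delta\rho)=K_{\bar v}(h_0\,\delta\rho,\delta\rho)$. By (\ref{com}), we conclude that
\[
|K_h(\delta\cJ,\delta\rho)|\le|K_{h_0}(\nu,\delta\rho)|+|K_{\bar v}(h_0\,\delta\rho,\delta\rho)|\le C\,\cE(\delta\rho).
\]
With (\ref{Q1}) and (\ref{Q2}) this gives $Q(t)\le C|\int_0^tQ|$ for almost every $t$ in a bounded interval. By Gronwall's lemma $Q=0$ almost everywhere, and weak continuity gives $\rho_t=\bar\rho_t$ for all $t$. \QED

\st{Theorem 5.8.} \emph{Let $g>0$, and let $V$ be smooth with each derivative of order at least two bounded. Let the initial data of (\ref{H}) be in local equilibrium with a regular profile $\bar\rho_0$. Denote by $\bar\rho$ the global smooth solution of (\ref{ghd1}), (\ref{ghd2}) given by Proposition 5.2. Then, almost surely,
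\be
\lim_{N\to\infty}\int\Phi\,d\rho^N_t=\iint\Phi(x,\la)\,\bar\rho(t,x,\la)\,dx\,d\la
\ee
for every continuous $\Phi$ of polynomial growth, locally uniformly in $t\in\bR$. In particular, the densities of particles, momentum and energy converge.}

\st{Proof.} By Theorem 4.5, the sequence $\rho^N$ is almost surely relatively compact and its limit points are weak solutions with initial value $\bar\rho_0$. By Lemmas 5.6 and 5.7, they all equal $\bar\rho$. The moment bounds of Lemma 4.1 extend the convergence to functions of polynomial growth. \QED

\section{Discussion}

We have derived generalized hydrodynamics, including its force term, from the Newtonian dynamics of the hyperbolic Sutherland gas. The duality entered in two ways. The two expressions (\ref{G}) and (\ref{CB}) for the same minor determined the effective velocity. The equality of the Liouville measures of the two models gave the entropy inequality. No ergodic property of the dynamics and no localization of the Lax eigenvectors was needed.

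Some questions remain open. For $V\neq0$ and data outside Definition 5.3, we have proved that all limit points solve the hydrodynamic equations, but not that the limit point is unique. Regular profiles have a constant $\beta$ in (\ref{reg}), so Gaussian tails with a position-dependent temperature are covered by Theorems 4.5 and 4.6 but not by Theorem 5.8. Our arguments give no rate of convergence. They say nothing about times $t$ that grow with $N$, on which the trap is expected to cause relaxation \cite{CBM}.

It would also be natural to treat the hyperbolic Ruijsenaars-Schneider system. Its dual Lax matrix is again of Cauchy type \cite{R}, and we expect an analogue of Section 3 to hold. We have not examined the estimates that Sections 4 and 5 would require in that case.

\appendix
\section{Global smooth solutions}

Here we prove Proposition 5.2. We drop the bars and solve (\ref{tr}) for the occupation function.

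\subsection{The velocity as a function of the occupation function}

By (\ref{FT}) and the partial fraction expansion of $\coth$,
\be
\frac1{\hat\vp(k)}=\frac{|k|+k\coth(gk/2)}{4\pi}=\frac1{2\pi g}+\frac{|k|}{4\pi}+\frac1{\pi g}\sum_{l\ge1}\frac{k^2}{k^2+(2\pi l/g)^2}.
\ee
Each non-constant term is a L\'evy exponent, so $e^{-s/\hat\vp}$ is positive definite for $s>0$. For $\kappa>0$, the operator $T_\kappa:=T(1+\kappa T)^{-1}$ has the symbol $\int_0^\infty e^{-s\kappa-s/\hat\vp}\,ds$. It is therefore the convolution with a positive measure of mass $2\pi g/(1+2\pi g\kappa)<1/\kappa$.

If $0\le\eta\le\kappa$, then the equation $f+T(\eta f)=f_0$ is equivalent to
\be
f=(1-\kappa T_\kappa)f_0+T_\kappa\bigl((\kappa-\eta)f\bigr).
\ee
The last term defines a positivity preserving contraction of $L^\infty$. Hence $1+T\eta$ is invertible on $L^\infty$, with a bound depending only on $g$ and $\kappa$. We define
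\be
\sigma:=(1+T\eta)^{-1}1,\quad\rho:=\eta\sigma,\quad w:=\sigma^{-1}(1+T\eta)^{-1}\bigl((\la\vp)*\rho\bigr),\quad v:=\la+w .
\label{dress}\ee
The Neumann series shows that $(1+2\pi g\kappa)^{-1}\le\sigma$, and $\sigma=1-T\rho\le1$. Since $(\la\vp)*\rho=\la T\rho-T(\la\rho)$, the function $v$ solves (\ref{ghd3}).

\subsection{Local existence}

Put $\kappa:=\sup\eta_0$, fix $m\ge2$ and let
\[
\|\eta\|_k:=\sum_{|\alpha|\le k}\sup\,(1+x^2+\la^2)^m|\partial^\alpha\eta| .
\]
The convolutions in (\ref{dress}) commute with $\partial_x$ and $\partial_\la$. Differentiating and subtracting the integral equations, we obtain for functions with values in $[0,\kappa]$ and for $k\ge1$
\[
\|w\|_{C^k}\le C(\|\eta\|_{k-1})(1+\|\eta\|_k),\qquad\|w[\eta]-w[\eta']\|_\infty\le C(\|\eta\|_0,\|\eta'\|_0)\,\|\eta-\eta'\|_0 .
\]
Consider the map that sends $\eta$ to the solution of the linear transport equation with the field $(\la+w[\eta],F)$ and initial value $\eta_0$. It preserves the range $[0,\kappa]$. By the method of characteristics, on a short time interval it preserves a ball of $\|\cdot\|_k$ and contracts it in $\|\cdot\|_0$. This gives a unique local solution of (\ref{tr}).

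For $k\ge2$, the terms containing derivatives of order $k$ enter the differentiated equation linearly. Thus $\|\eta\|_k$ obeys a linear Gronwall inequality with coefficients controlled by $\|\eta\|_{k-1}$. The solution therefore continues, with all these norms finite, as long as $\|\eta\|_1$ stays bounded.

Put $R:=\partial_t\sigma+\partial_x(v\sigma)+F\partial_\la\sigma$. From $\sigma=1-T\rho$, $v\sigma=\la-T(v\rho)$ and (\ref{tr}), we see that $R$ is bounded and $R=-T(\eta R)$. Hence $R=0$. Together with (\ref{tr}), this gives (\ref{ghd1}) and the conservation of mass and of $\cH$.

\subsection{Global bounds}

Since $|\la\vp(\la)|\le C/(1+|\la|)$, $\rho\le\kappa$ and $\int\rho\,d\la\le C\|\eta\|_0$, we have $|w|\le C\log(2+\|\eta\|_0)$. Along the characteristics, $\eta$ is constant and the logarithm of the weight changes at a rate $O(1+|w|)$. Gronwall's lemma for $\log(2+\|\eta\|_0)$ then bounds $\|\eta\|_0$ and $w$ on bounded time intervals.

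The operator $T$ maps $L^\infty$ into $C^{1/2}$, and $\la\vp\in C^{1/2}$. Hence $\sigma$ and $w$ are bounded in $C^{1/2}$ as functions of $\la$. Differentiation of (\ref{ghd2}) gives
\[
\sigma\,\partial_\la v=1+\int\vp'(\la-\la')\bigl(v(\la)-v(\la')\bigr)\rho(\la')\,d\la' ,
\]
which is bounded because $|\vp'(\la)|\le2/|\la|$. Let $D_t$ denote the derivative along the characteristics. The identity $R=0$ reads $D_t\sigma=-\sigma\partial_xv$. Differentiating (\ref{tr}), we find that $\partial_xv$ drops out of the system
\be
D_t\Bigl(\frac{\partial_x\eta}\sigma\Bigr)=-\frac{F'}\sigma\,\partial_\la\eta,\qquad
D_t(\partial_\la\eta)=-(\sigma\,\partial_\la v)\,\frac{\partial_x\eta}\sigma .
\ee
This linear system has bounded coefficients, so $\|\eta\|_1$ stays bounded and the solution is global. As $m$ and $k$ are arbitrary, $\eta$ remains a Schwartz function. The stated bounds on $1-\sigma$ and $w$ follow from (\ref{dress}).

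Finally, $\gamma=\log\eta+\beta(\la^2/2+V)$ satisfies $D_t\gamma=\beta V'w$. The right-hand side and the field $(\la+w,F)$ have bounded derivatives of every positive order. This property of $\gamma$ is therefore preserved, which completes the proof of Proposition 5.2. \QED

\end{document}
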